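\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem}
\numberwithin{theorem}{section} \numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Indivisibility in half-integral weight]
{Indivisibility of coefficients of half-integral weight modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
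A unary theta series has about $\sqrt{X}$ nonzero coefficients up to $X$. Other half-integral weight modular forms are expected to have far more coefficients which are nonzero modulo a given prime, but the general lower bounds in the literature do not exceed $\sqrt{X}$. Here we prove that a holomorphic form has $\gg X^{7/10}/(\log X)^3$ nonzero coefficients modulo an odd prime, unless its reduction is supported on finitely many square classes. For every prime $\ell\geq 5$, we deduce the same bound for the number of partition numbers, and of Hurwitz class numbers, which are not divisible by $\ell$. Along a sequence $X\to\infty$, it also holds for imaginary quadratic fields with class number prime to $\ell$.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Class numbers of quadratic fields, central values of twisted $L$-functions, and partition numbers are all encoded by modular forms of half-integral weight. One would like to know how often such numbers fail to be divisible by a given prime. In integral weight this question is answered by Galois representations. In half-integral weight the Hecke operators only relate coefficients whose indices differ by a square factor, and much less is known.

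To fix notation, let
\[
F(\tau)=\sum_{n\geq 0}a(n)q^n \qquad (q:=e^{2\pi i\tau})
\]
be a holomorphic modular form of weight $k+\frac12$ on $\Gamma_1(N)$, where $4\mid N$. We assume that the $a(n)$ lie in a number field $K$ and are integral at a prime $\lambda$ of $K$ above an odd prime $\ell$. We put
\[
\mathcal N_F(X):=\#\{1\leq n\leq X \ : \ a(n)\not\equiv 0\pmod{\lambda}\}.
\]
We call $F$ \emph{thin} if the integers $n\geq 1$ with $a(n)\not\equiv 0\pmod\lambda$ have only finitely many distinct square-free parts. Unary theta series are thin, and every thin form has $\mathcal N_F(X)\ll\sqrt X$.

Ono and Skinner \cite{OS} and Bruinier \cite{Bruinier} gave conditions which guarantee that an eigenform is not thin. For cusp forms which are not thin, Bruinier and Ono \cite{BO} obtained $\mathcal N_F(X)\gg \sqrt X/\log X$. Bella\"iche, Green and Soundararajan \cite{BGS} improved this to $\sqrt X/\log\log X$, for every weakly holomorphic form which is nonzero modulo $\lambda$. Their theorem applies to the partition function $p(n)$, where it sharpens work of Ahlgren \cite{Ahlgren} and others.

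The situation for class numbers is similar. Cohen and Lenstra \cite{CL} predict that a positive proportion of the negative fundamental discriminants $D$ have $\ell\nmid h(D)$, and for $\ell=3$ this is a theorem of Davenport and Heilbronn \cite{DH}. For $\ell\geq5$, Kohnen and Ono \cite{KO} found $\gg\sqrt X/\log X$ such discriminants with $|D|\leq X$. Beckwith \cite{Beckwith} reached the same bound under the local conditions considered by Wiles \cite{Wiles}.

It is suggested in \cite{BGS} that $\mathcal N_F(X)\gg X$ may hold whenever $F$ is not congruent to a unary theta series. On the other hand, Ahlgren, Beckwith and Raum \cite{ABR} point out that theta series form a natural barrier to improving the known estimates. The first question is therefore the following.

\begin{problem}
Is there a $\delta>0$ for which $\mathcal N_F(X)\gg X^{\frac12+\delta}$ whenever $F$ is not thin?
\end{problem}

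We show that every $\delta<1/5$ has this property.

\begin{theorem}\label{MainTheorem}
If $F$ is not thin, then for all sufficiently large $X$ we have
\begin{equation}\label{mainbound}
\mathcal N_F(X)\gg_{F,\lambda}\frac{X^{7/10}}{(\log X)^3}.
\end{equation}
\end{theorem}

The hypothesis can be checked on a single coefficient. It holds as soon as $a(n)\not\equiv0\pmod\lambda$ for one $n\geq1$ whose square-free part does not divide $\ell N$ (see Lemma~\ref{NotThin}). This gives the following applications.

\begin{corollary}\label{Partitions}
If $\ell\geq5$ is prime, then for all sufficiently large $X$ we have
\[
\#\left\{n\leq X \ : \ \leg{1-24n}{\ell}=-1 \text{ and } \ell\nmid p(n)\right\}\gg_\ell \frac{X^{7/10}}{(\log X)^3}.
\]
\end{corollary}

\begin{corollary}\label{ClassNumbers}
Let $\ell\geq 5$ be prime.
\begin{enumerate}
\item For all sufficiently large $X$, the Hurwitz class number $H(n)$ is nonzero modulo $\ell$ for $\gg_\ell X^{7/10}/(\log X)^3$ integers $n\leq X$.
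\item If $\mathfrak D$ is the set of negative fundamental discriminants $D$ with $\ell\nmid h(D)$, then
\[
\limsup_{X\to\infty}\ \frac{(\log X)^3}{X^{7/10}}\cdot\#\{D\in\mathfrak D \ : \ |D|\leq X\}>0.
\]
\item Let $S$ be a finite set of primes, and suppose that $D_0\in\mathfrak D$ has a prime factor outside $S\cup\{2,\ell\}$. Then {\rm (2)} remains true if we only count those $D$ for which $D/D_0$ is a square in $\Q_v$ for every $v\in S$.
\end{enumerate}
\end{corollary}

\noindent{\it Two remarks.}

\noindent 1) We do not prove the expected bound $\mathcal N_F(X)\gg X$. Moreover, for fundamental discriminants we obtain the exponent $7/10$ only along a sequence of values of $X$. The reason is that, for a particular $X$, most of the integers counted by $\mathcal N_F(X)$ might be square multiples of much smaller ones.

\noindent 2) The same implied constants cannot be expected for all forms, and we make no attempt to compute them. Throughout, they depend on $F$ and $\lambda$.

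\medskip
Like Kohnen and Ono, we study the coefficients $a(pn)$ for large primes $p$. However, we use relations among them which are quadratic. For two auxiliary primes $m,m'$ of size $M$, we construct an integral weight form of level prime to $p$ with the shape
\[
h_p(m\tau)h_p(m'\tau)+(p+1)\sum_{\substack{p\nmid nn'\\ p\mid nm'+n'm}}a(pn)a(pn')\,q^{(nm'+n'm)/p}.
\]
Here $h_p$ involves the quadratic twist of $F$ modulo $p$. Suppose that the sum has few nonzero terms with $n,n'\ll pM$. Using Jacobi forms, we show that the reduction of this form then belongs to a list of bounded length which does not depend on $p$. If $F$ is not thin, then there are too many essentially different series $h_p$ for this to happen for all $p$. Averaging over $m$ and $m'$, with $M\asymp\sqrt p$, produces about $p^{3/4}$ nonzero coefficients $a(pn)$ with $pn\ll p^{5/2}$. Summing over $p$ then gives the exponent $7/10$.

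In Section~\ref{Section2} we collect the facts about modular forms modulo $\lambda$ that we require. In Section~\ref{Section3} we construct the forms above, and we reduce Theorem~\ref{MainTheorem} to a lower bound for the number of solutions of a congruence (see Theorem~\ref{Criterion}). In Section~\ref{Section4} we establish this bound and deduce the corollaries.

\section{Some relevant facts about modular forms}\label{Section2}

Here we set up our conventions, and we draw two consequences from theorems of Sturm and of Deligne and Rapoport.

We extend $\lambda$ to a place of $\overline\Q$. A series is \emph{integral} if its coefficients lie in a number field and are integral at this place. Congruences without a stated modulus refer to this place, a bar denotes reduction, and $\ord f$ is the least exponent of $q$ occurring in $\overline f$. The residue field of $\lambda$ in $K$ is denoted by $\F$. We write $e(x):=e^{2\pi ix}$,
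\[
\theta(\tau):=\sum_{r\in\Z}q^{r^2},\qquad \kappa:=2k+1.
\]
After replacing $N$ by $4\ell N$, we may assume that $16\ell\mid N$, and that both
\[
F_0(\tau):=F(\tau)\qquad\text{and}\qquad F_1(\tau):=F(4\tau)
\]
are modular on $\Gamma:=\Gamma_1(N)$. This means that $F_i/\theta^\kappa$ is $\Gamma$-invariant. We write $F_i=\sum a_i(n)q^n$. A level $L$ is \emph{admissible} if $N\mid L$ and $\ell\nmid L/N$.

If $p\equiv1\pmod N$ is prime, then Shimura's Hecke operator \cite[Theorem~1.7]{Shimura} acts on the forms of weight $k+\frac12$ on $\Gamma$ by
\begin{equation}\label{Hecke}
F|T(p^2)=\sum_{n\geq0}\left(a(p^2n)+\leg{n}{p}p^{k-1}a(n)+p^{2k-1}a(n/p^2)\right)q^n.
\end{equation}

\begin{theorem}[Sturm \cite{Sturm}]\label{SturmThm}
If $f\not\equiv0$ is an integral holomorphic modular form of weight $w\in\Z$ on $\Gamma_1(L)$, then
$\ord f\leq \frac{w}{12}[\SL_2(\Z):\Gamma_1(L)]$.
\end{theorem}

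Let $\mathcal V$ be the set of reductions of the integral holomorphic forms of weight $k+\frac12$ on $\Gamma$ with coefficients in $K$. Multiplying by $\theta$ and applying Theorem~\ref{SturmThm}, we see that $\mathcal V$ is finite.

The next result is the $q$-expansion principle \cite[VII, Corollary~3.12]{DR}. It is recorded in this form in \cite[Section~2]{ABR}.

\begin{theorem}[Deligne and Rapoport]\label{qexp}
Let $f$ be an integral holomorphic modular form of positive integer weight on $\Gamma(L)$, where $L$ is admissible. If $\gamma\in\Gamma_0(N)$, then $f|\gamma$ is integral, and $f|\gamma\equiv0$ if and only if $f\equiv0$.
\end{theorem}

Consider quotients $f_1/f_0$ of two such forms of equal weight, with $f_0\not\equiv 0$. By Theorem~\ref{qexp}, their reductions form a field on which $\Gamma$ acts by automorphisms. Let $\Phi$ be the set of $\Gamma$-invariant elements of this field which can be written as $\overline{f_1}/\overline{f_0}$, where $f_0$ and $f_1$ have weight $\kappa$ and coefficients in $K$. We stress that their admissible level is not bounded.

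\begin{lemma}\label{PhiFinite}
The set $\Phi$ is finite.
\end{lemma}

\begin{proof}
Put $I_0:=[\SL_2(\Z):\Gamma]$. Suppose that $\varphi=\overline{f_1}/\overline{f_0}$ is nonzero and $\Gamma$-invariant, where $f_0,f_1$ have weight $w$ on $\Gamma(L)$, and let $d:=[\Gamma:\Gamma(L)]$. Then $\varphi^d$ is the quotient of the reductions of the two products $\prod_{\gamma\in\Gamma(L)\backslash\Gamma}f_i|\gamma$. These are forms of weight $wd$ on $\Gamma$, and their reductions are nonzero. Theorem~\ref{SturmThm} gives $|\ord\varphi|\leq wI_0/12$.

We apply this to the elements of $\Phi$ with $w=\kappa$, and to their differences with $w=2\kappa$. It follows that an element of $\Phi$ is determined by its coefficients at the exponents $\nu$ with $|\nu|\leq\kappa I_0/6$. Invariance under $\tau\mapsto\tau+1$ forces $e(\nu)\equiv1$ for every exponent which occurs. Since the level is admissible, this gives $\nu\in\frac1N\Z$. The coefficients lie in the finite field $\F$, and so the lemma follows.
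\end{proof}

The following test is in the spirit of Bruinier's work \cite{Bruinier}.

\begin{lemma}\label{NotThin}
Suppose that $a(n)\not\equiv0$ for some $n\geq1$ whose square-free part has a prime factor $p\nmid N$. Then $F$ is not thin.
\end{lemma}

\begin{proof}
Suppose that only finitely many square-free parts $t$ occur. Choose a prime $r$, dividing neither $N$ nor any of them, such that $\leg tr=-1$ exactly when $p\mid t$. By the theory of twists,
\[
f:=\Big(\sum_{\leg nr=-1}a(n)q^n\Big)^2
\]
has weight $\kappa$ on $\Gamma_1(L)$, where $L/N$ is a power of $r$. Its reduction is a nonconstant series in $q^p$.

Assume that $\overline f$ is a series in $q^Q$, where $Q$ is a power of $p$, so that $f(\tau+1/Q)\equiv f(\tau)$. Choose $c\equiv0\pmod L$ with $c\equiv-Q\pmod{Q^2}$. Then
\[
\begin{pmatrix}Q&1\\0&Q\end{pmatrix}\begin{pmatrix}1&0\\c&1\end{pmatrix}
=\gamma\begin{pmatrix}Q^2&0\\0&1\end{pmatrix},\qquad
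\gamma:=\begin{pmatrix}(Q+c)/Q^2&1\\c/Q&Q\end{pmatrix}\in\Gamma_0(L).
\]
Applying Theorem~\ref{qexp} to $f(\tau+1/Q)-f(\tau)$ and the matrix $\sm10c1$, we obtain $f(\tau)\equiv Q^\kappa(f|\gamma)(Q^2\tau)$. Since $f|\gamma$ is again modular on $\Gamma_1(L)$, it follows that $\overline f$ is a series in $q^{Q^2}$. By iteration $\overline f$ is constant, which is a contradiction.
\end{proof}

\section{Coefficients at the multiples of a prime}\label{Section3}

Here we attach integral weight forms to the coefficients $a(pn)$, and we end with the criterion that will be used for Theorem~\ref{MainTheorem}. From now on $p\equiv1\pmod N$ is prime. In particular, we have $p\equiv1\pmod\ell$. We let $\Gamma^0(t)$ be the group of $\sm abcd\in\SL_2(\Z)$ with $t\mid b$, and we put $\Gamma':=\Gamma\cap\Gamma^0(p)$.

\subsection{Traces and the work of Shimura}

Let $\mathcal K$ be the field of modular functions which are invariant under some $\Gamma(L)$ with $p\nmid L$. Define $\mathcal K'$ in the same way, using the groups $\Gamma(L)\cap\Gamma^0(p)$. The extension $\mathcal K'/\mathcal K$ has degree $p+1$. If $f$ is invariant under $\Gamma(L)\cap\Gamma^0(p)$, then its trace is
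\begin{equation}\label{Trace}
\Tr f=\sum_{j=0}^{p-1}f(\tau+jL)+f(\gamma_\infty\tau),
\end{equation}
where $\gamma_\infty\in\Gamma(L)$ is congruent to $\sm0{-1}10$ modulo $p$. We extend the trace to all integral and half-integral weights by $\Tr(\theta^af):=\theta^a\Tr f$. This is the usual trace of modular forms, and so it preserves holomorphy.

Let $\mathcal I$ be the group of matrices in $\GL_2^+(\Q)\cap\GL_2(\Z_{(p)})$ whose upper right entry is divisible by $p$. If $\alpha\in\mathcal I$, then $f\mapsto f\circ\alpha$ is an automorphism of $\mathcal K'$ which preserves $\mathcal K$. Therefore
\begin{equation}\label{Commute}
\Tr(f\circ\alpha)=(\Tr f)\circ\alpha\qquad(f\in\mathcal K').
\end{equation}
If $\alpha$ is upper triangular, then $\theta\circ\alpha$ is a theta series of level prime to $p$, and so it lies in $\theta\mathcal K$. For such $\alpha$, equation (\ref{Commute}) holds in every weight.

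For $i\in\{0,1\}$ we define
\begin{equation}
G_i(\tau):=\sum_{n\geq0}a_i(pn)q^{n/p},\qquad g_i:=G_i/\theta^\kappa.
\end{equation}
Note that $G_1(\tau)=G_0(4\tau)$.

\begin{lemma}\label{TraceG}
The series $G_i$ is a holomorphic modular form of weight $k+\frac12$ on $\Gamma'$, and $\Tr G_i=p\,F_i|T(p^2)$.
\end{lemma}

\begin{proof}
Since $p^2$ is a square, $\theta(\tau/p^2)$ and $\theta(\tau)$ have the same multiplier on $\Gamma\cap\Gamma^0(p^2)$. Hence $F_i(\tau/p^2)$ is modular on this group. Its trace to $\Gamma'$ is
\[
\sum_{j=0}^{p-1}F_i\left(\frac{\tau+pj}{p^2}\right)=p\,G_i(\tau).
\]
By the double coset definition of $T(p^2)$ in \cite[Section~1]{Shimura}, its trace to $\Gamma$ is $p^2F_i|T(p^2)$. The lemma follows from the transitivity of traces.
\end{proof}

\subsection{A bilinear pairing}

For a form $f\in\theta^a\mathcal K'$, let $f^\circ$ be the sum of the terms in its $q$-expansion whose exponents are $p$-integral. We define
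\[
f^*:=f-f^\circ,\qquad f^\sharp:=(p+1)f^\circ-\Tr f,
\]
and
\begin{equation}\label{PairingDef}
\langle f,g\rangle:=\frac1p\Big((p+1)\Tr(fg)-\Tr f\cdot\Tr g\Big).
\end{equation}
This pairing is symmetric, its values have level prime to $p$, and factors of level prime to $p$ can be taken out of either argument.

\begin{lemma}\label{Pairing}
We have that
\begin{equation}\label{PairingFormula}
\langle f,g\rangle=f^\sharp g^\sharp+(p+1)(f^*g^*)^\circ.
\end{equation}
\end{lemma}

\begin{proof}
The sum over $j$ in (\ref{Trace}) equals $pf^\circ$. Therefore $f^\infty:=\Tr f-pf^\circ$ satisfies $(fg)^\infty=f^\infty g^\infty$, and $f^\sharp=f^\circ-f^\infty$. Since $(fg)^\circ=f^\circ g^\circ+(f^*g^*)^\circ$, we find that
\begin{align*}
p\langle f,g\rangle&=(p+1)\big(p(f^*g^*)^\circ+pf^\circ g^\circ+f^\infty g^\infty\big)-(pf^\circ+f^\infty)(pg^\circ+g^\infty)\\
&=p(p+1)(f^*g^*)^\circ+p(f^\circ-f^\infty)(g^\circ-g^\infty).\qedhere
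\end{align*}
\end{proof}

The operations $f\mapsto f^\circ,f^*,f^\sharp$ commute with upper triangular elements of $\mathcal I$, and Lemma~\ref{TraceG} shows that $G_i^\sharp$ is integral. Now let $\alpha,\beta\in\mathcal I$ be upper triangular integer matrices with determinants prime to $\ell$. It follows that $\langle G_i\circ\alpha,G_j\circ\beta\rangle$ is an integral holomorphic form of weight $\kappa$, whose level is admissible and prime to $p$.

We write
\[
h_p:=G_0^\sharp=\sum_{n\geq0}c_p(n)q^n,\qquad F|T(p^2)=\sum_{n\geq0}b_p(n)q^n.
\]
Then $c_p(n)=(p+1)a(p^2n)-pb_p(n)$, and so (\ref{Hecke}) gives
\begin{equation}\label{cp}
c_p(n)\equiv b_p(n)-2\leg npa(n)\qquad(1\leq n<p).
\end{equation}
For primes $m,m'\nmid pN$ we put
\[
P_{p,m,m'}:=\langle G_0(m\tau),G_0(m'\tau)\rangle.
\]
By Lemma~\ref{Pairing}, this is the form described in the introduction:
\begin{equation}\label{PFormula}
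P_{p,m,m'}=h_p(m\tau)h_p(m'\tau)+(p+1)\sum_{\substack{p\nmid nn'\\ p\mid nm'+n'm}}a(pn)a(pn')\,q^{(nm'+n'm)/p}.
\end{equation}

\subsection{Criterion for proving Theorem~\ref{MainTheorem}}

Fix a prime $s_0\equiv1\pmod4$ which does not divide $N$, and let
\[
C:=(k+1)\,[\SL_2(\Z):\Gamma_1(Ns_0)].
\]
For large $M$, let $\mathcal M$ be the set of primes $m\in(M,2M]$ with
\[
m\equiv1\pmod N\qquad\text{and}\qquad\leg m{s_0}=\leg{s_0}m=-1.
\]
For $p>2M$, let $B_p$ be the set of integers $1\leq n\leq 2CpM$ such that $p\nmid n$ and at least one of $a_0(pn),a_1(pn)$ is nonzero modulo $\lambda$. Finally, we put
\[
E_p(m,m'):=\#\{(n,n')\in B_p\times B_p \ : \ nm'+n'm\equiv0\pmod p\}.
\]

\begin{theorem}\label{Criterion}
Suppose that there are a constant $\delta>0$ and reduced residue classes $\mathcal P_1,\dots,\mathcal P_J$, each contained in $1+N\Z$, with the following property. For all large $M$ and all distinct $m,m'\in\mathcal M$, there is an index $i$ such that
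\begin{equation}\label{ManySolutions}
E_p(m,m')\geq\frac{\delta M}{(\log M)^2}\qquad\text{for every prime $p>2M$ in $\mathcal P_i$.}
\end{equation}
Then (\ref{mainbound}) holds.
\end{theorem}

\begin{proof}
Given a large $X$, define $M$ by $X=128CM^5$. Some index $i$ satisfies (\ref{ManySolutions}) for $\gg M^2/(\log M)^2$ pairs $(m,m')$. Let $p\in\mathcal P_i$ be a prime with $4M^2<p\leq8M^2$.

A pair $(n,n')\in B_p\times B_p$ is counted by $E_p(m,m')$ for at most one ordered pair of distinct primes in $\mathcal M$. Indeed, if it is also counted for $(m_1,m_1')$, then $mm_1'\equiv m'm_1\pmod p$. Both sides are at most $4M^2$, and so they are equal. This forces $(m,m')=(m_1,m_1')$. Summing (\ref{ManySolutions}) now gives
\[
|B_p|^2\gg\frac{M^3}{(\log M)^4}.
\]
Since $a_1(pn)=a(pn/4)$, there are at least $|B_p|/2$ positive multiples of $p$, all at most $2Cp^2M\leq X$, at which the coefficient of $F$ is nonzero modulo $\lambda$.

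There are $\gg M^2/\log M$ choices for $p$, and an integer up to $X$ is divisible by at most two of them. Therefore $\mathcal N_F(X)\gg M^{7/2}/(\log M)^3$, which is (\ref{mainbound}).
\end{proof}

\section{The proof of Theorem~\ref{MainTheorem}}\label{Section4}

Here we verify the hypothesis of Theorem~\ref{Criterion}. We first show that a small value of $E_p(m,m')$ leaves only boundedly many possibilities for the reduction of $P_{p,m,m'}$. We then compare different primes $p$.

\subsection{Jacobi forms modulo $\lambda$}

We refer to Eichler and Zagier \cite{EZ} for Jacobi forms. We allow several elliptic variables $z_1,\dots,z_g$, with positive integer indices $\mu_1,\dots,\mu_g$, and all of our Jacobi forms are holomorphic at the cusps. Put $\zeta_j:=e(z_j)$. For an integral series $\phi=\sum c(n,r)q^n\zeta_1^{r_1}\cdots\zeta_g^{r_g}$ and $x\in\R^g$, let
\[
v(\phi,x):=\inf\Big\{n+\sum_{j}(r_jx_j+\mu_jx_j^2) \ : \ c(n,r)\not\equiv0\Big\}.
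\]
This is the order function of Gritsenko, Skoruppa and Zagier \cite{GSZ}, taken modulo $\lambda$. Specialization to torsion points has been used to bound vanishing orders by Aoki and by Li and Wang (see \cite{LW}), and modulo primes by Richter and Westerholt-Raum \cite{RW}. We use it to bound the mean of $v$, independently of the indices.

\begin{proposition}\label{Mean}
If $\phi\not\equiv0$ is an integral Jacobi form of weight $w\in\Z$ on $\Gamma_1(L)$, then
\[
\int_{[0,1]^g}v(\phi,x)\,dx\leq\frac w{12}\,[\SL_2(\Z):\Gamma_1(L)].
\]
\end{proposition}

\begin{proof}
Every term of $\phi$ has $n\geq\sum r_j^2/4\mu_j$. Completing squares, we see that $v(\phi,x)\geq0$, and that only finitely many pairs $(n,r)$ attain the infimum as $x$ ranges over a compact set. Hence $v(\phi,\cdot)$ is continuous. It is $\Z^g$-periodic by the elliptic transformation law.

First suppose that $g=1$, and denote the index by $\mu$. For $(x,y)\in\Q^2$, put
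\[
\phi_{(x,y)}(\tau):=e\big(\mu(x^2\tau+xy)\big)\,\phi(\tau,x\tau+y).
\]
By \cite[Theorems~1.3 and~1.4]{EZ}, this is a holomorphic modular form of weight $w$, and $\phi_{(x,y)}|\gamma=\phi_{(x,y)\gamma}$ for $\gamma\in\Gamma_1(L)$. If $(x,y)\in\frac1t\Z^2$, then changing $(x,y)$ by an element of $\Z^2$ multiplies $\phi_{(x,y)}$ by a $t$th root of unity. Consequently,
\[
f_t:=\prod_{\substack{0\leq a,b<t\\(a,b)\neq(0,0)}}\phi_{(a/t,\,b/t)}^{\,t}
\]
is an integral modular form of weight $wt(t^2-1)$ on $\Gamma_1(L)$.

We claim that $\ord\phi_{(a/t,b/t)}=v(\phi,a/t)$ for every factor, provided that $t$ is a sufficiently large prime. Suppose that $a\neq0$ and that $(n,r)$ and $(n',r')$ both attain the infimum at $a/t$. Then $t\mid r-r'$. Since $r$ and $r'$ are bounded, the two pairs coincide, and there is no cancellation. If $a=0$, then the relevant coefficient is a fixed nonzero Laurent polynomial over $\overline\F$ evaluated at an element of order $t$. This is nonzero for large $t$, which proves the claim.

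Thus $f_t\not\equiv0$, and $\ord f_t\geq t^2\sum_{a=1}^{t-1}v(\phi,a/t)$. Theorem~\ref{SturmThm} gives
\[
\frac1t\sum_{a=1}^{t-1}v(\phi,a/t)\leq\frac w{12}\,[\SL_2(\Z):\Gamma_1(L)],
\]
and we let $t\to\infty$.

For general $g$, put $u:=(1,b,\dots,b^{g-1})$ and $\phi_b(\tau,z):=\phi(\tau,uz)$, where $b$ is a positive integer. This is a Jacobi form in one elliptic variable, and $v(\phi_b,x)\geq v(\phi,ux)$. Each power of $q$ in $\phi$ carries only finitely many vectors $r$, and so $\phi_b\not\equiv0$ for large $b$. As $b\to\infty$, the closed curves $x\mapsto ux$ become equidistributed in $(\R/\Z)^g$ by Weyl's criterion. The result therefore follows from the case $g=1$.
\end{proof}

\subsection{A determinant congruence}

For $m\in\mathcal M$, let
\[
A_m:=\left\{\begin{pmatrix}1&pj\\0&m\end{pmatrix} \ : \ 0\leq j<m\right\}\cup\left\{\begin{pmatrix}m&0\\0&1\end{pmatrix}\right\}\subset\mathcal I.
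\]
Every integer matrix of determinant $m$ lies in $\SL_2(\Z)\alpha$ for a unique $\alpha\in A_m$. Let $s\in\{1,s_0\}$ and $\gamma\in\Gamma'\cap\Gamma_0(s)$. Reducing modulo $N$, $p$ and $s$, we find that there is a permutation $\alpha\mapsto\widetilde\alpha$ of $A_m$ for which
\begin{equation}\label{Cosets}
\alpha\gamma\in(\Gamma'\cap\Gamma_0(s))\,\widetilde\alpha.
\end{equation}
We let $\mathcal G_m$ be the set of forms $G_i\circ\alpha$, where $i\in\{0,1\}$ and $\alpha\in A_m$.

\begin{proposition}\label{RankOne}
Suppose that $M\geq4096C$, that $p>2M$, and that $m,m'\in\mathcal M$ are distinct primes with
\begin{equation}\label{Few}
E_p(m,m')\leq\frac M{256C}.
\end{equation}
Then for all $f_1,f_2\in\mathcal G_m$ and $f_1',f_2'\in\mathcal G_{m'}$ we have
\begin{equation}\label{Minor}
\langle f_1,f_1'\rangle\langle f_2,f_2'\rangle\equiv\langle f_1,f_2'\rangle\langle f_2,f_1'\rangle.
\end{equation}
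\end{proposition}

\begin{proof}
We begin by assembling the elements of $\mathcal G_m$ into Jacobi forms. For $s\in\{1,s_0\}$, let $\psi_s:=\leg\cdot s$ and
\[
\vartheta_s(\tau,z):=\sum_{r\in\Z}q^{sr^2}\zeta^{2sr}.
\]
This series has weight $\frac12$, index $s$, and the multiplier of $\theta(s\tau)$. Hence $\phi:=G_i\vartheta_s$ is a Jacobi form of weight $k+1$ and index $s$ on $\Gamma'\cap\Gamma_0(s)$, with character $\sm abcd\mapsto\psi_s(d)$. We apply the index raising operator of \cite[Section~4]{EZ}, and put
\[
\xi(\tau,z):=\frac1m\sum_{j=0}^{m-1}\phi\left(\frac{\tau+pj}m,z\right)+\psi_s(m)\,m^k\phi(m\tau,mz).
\]
The lower right entries in (\ref{Cosets}) multiply modulo $s$. It follows that $\xi$ is a Jacobi form of index $sm$, with the same weight, group and character as $\phi$. Its expansion is
\[
\xi=\sum_{r\in\Z}Y_{i,s,r}(\tau)\,q^{sr^2/m}\zeta^{2sr},
\]
where
\begin{equation}\label{Components}
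Y_{i,s,r}:=\sum_{n\equiv-psr^2\ (\mathrm{mod}\ m)}a_i(pn)q^{n/(pm)}+
\begin{cases}\psi_s(m)\,m^kG_i(m\tau)&\text{if }m\mid r,\\0&\text{otherwise.}\end{cases}
\end{equation}
As $s$ and $r$ vary, $-psr^2$ takes every value modulo $m$, because $s_0$ is a nonresidue. For $r=0$, the two choices of $s$ give opposite signs in front of $G_i(m\tau)$. Since $2m$ is a unit at $\lambda$, every element of $\mathcal G_m$ is a linear combination of the $Y_{i,s,r}$ with integral coefficients.

Define $\xi'$ and $Y'_{i',s',r'}$ in the same way, using $m'$. Both sides of (\ref{Minor}) are linear in each of the four arguments. It therefore suffices to prove (\ref{Minor}) when $f_1,f_2$ are among the $Y_{i,s,r}$ and $f_1',f_2'$ are among the $Y'_{i',s',r'}$.

We define $\Psi:=\langle\xi(\tau,z),\xi'(\tau,z')\rangle$ by (\ref{PairingDef}), using the trace of Jacobi forms from $\Gamma_1(Ns_0)\cap\Gamma^0(p)$ to $\Gamma_1(Ns_0)$. It is a Jacobi form of weight $2k+2$ and indices $sm,s'm'$ on $\Gamma_1(Ns_0)$. The coset representatives for the trace may be chosen in $\Gamma(L)$ for any multiple $L$ of $Ns_0$ which is prime to $p$. Moreover, each theta series $\sum_{r\equiv r_0\,(\mathrm{mod}\,m)}q^{sr^2/m}\zeta^{2sr}$ transforms with the multiplier of $\theta$ under $\Gamma(4sm)$. These series can therefore be taken out of the trace, and we obtain
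\begin{equation}\label{PsiExpansion}
\Psi=\sum_{r,r'\in\Z}\langle Y_{i,s,r},Y'_{i',s',r'}\rangle\,q^{sr^2/m+s'r'^2/m'}\zeta^{2sr}\zeta'^{\,2s'r'}.
\end{equation}
By Lemma~\ref{Pairing}, we have
\begin{equation}\label{PsiSplit}
\Psi=\xi^\sharp(\tau,z)\,\xi'^{\,\sharp}(\tau,z')+(p+1)\mathcal E.
\end{equation}
Here $\xi^\sharp$ is obtained from $\xi$ by replacing each $Y$ with $Y^\sharp$, and $\mathcal E$ is obtained from (\ref{PsiExpansion}) by replacing $\langle Y,Y'\rangle$ with $(Y^*Y'^*)^\circ$. All of these series are integral. They satisfy $v\geq0$, because $Y^\sharp$ and $Y^*$ have no negative exponents.

Next we bound the measure of the set of $(x,x')\in(\R/\Z)^2$ at which $v(\mathcal E,(x,x'))<C$. At such a point there is a nonzero term of $\overline{\mathcal E}$ with
\[
\nu+sm\left(x+\frac rm\right)^2+s'm'\left(x'+\frac{r'}{m'}\right)^2<C,
\]
where $\nu\geq0$ is an exponent of $(Y^*Y'^*)^\circ$. In particular, $x$ and $x'$ lie within $\sqrt{C/M}$ of $-r/m$ and $-r'/m'$ respectively. The terms with $m\mid r$ or $m'\mid r'$ therefore account for measure at most $4\sqrt{C/M}$.

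For every other term, (\ref{Components}) shows that
\[
\nu=\frac n{pm}+\frac{n'}{pm'},\qquad p\nmid nn',\qquad a_i(pn)a_{i'}(pn')\not\equiv0,
\]
for some $n\equiv-psr^2\pmod m$ and $n'\equiv-ps'r'^2\pmod{m'}$. Since $\nu$ is $p$-integral and less than $C$, the pair $(n,n')$ is counted by $E_p(m,m')$. Each such pair allows at most two classes $r$ modulo $m$ and two classes $r'$ modulo $m'$. The measure in question is thus at most
\begin{equation}\label{Measure}
4\sqrt{\frac CM}+\frac{16C}M\,E_p(m,m')\leq\frac18.
\end{equation}

Now choose any two forms $\xi_1,\xi_2$ as above for $m$, and any two forms $\xi_1',\xi_2'$ for $m'$, allowing repetitions. Give them four independent elliptic variables, and put
\[
\mathcal D:=\det\Big(\langle\xi_a(\tau,z_a),\xi_b'(\tau,z_b')\rangle\Big)_{1\leq a,b\leq2}.
\]
This is an integral Jacobi form of weight $4k+4$ on $\Gamma_1(Ns_0)$. When we substitute (\ref{PsiSplit}), the two products $\xi_1^\sharp\xi_2^\sharp\xi_1'^{\,\sharp}\xi_2'^{\,\sharp}$ cancel. Each remaining term is one of the four series $\mathcal E$ multiplied by a series with $v\geq0$. By (\ref{Measure}), we have $v(\mathcal D,x)\geq C$ on a subset of $[0,1]^4$ of measure at least $\frac12$.

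If $\mathcal D\not\equiv0$, then Proposition~\ref{Mean} gives $C/2\leq C/3$, which is absurd. Hence $\mathcal D\equiv0$. Extracting the coefficient of each monomial in the four elliptic variables, we obtain (\ref{Minor}) for the forms $Y$ and $Y'$.
\end{proof}

\subsection{Modularity properties of $P_{p,m,m'}$}

The congruences (\ref{Minor}) force certain quotients to be invariant under the fixed group $\Gamma$. This leads to the following finiteness statement.

\begin{proposition}\label{List}
Let $\Lambda:=1+|\F|\,|\Phi|^2$. For each pair of distinct primes $m,m'\in\mathcal M$, there is a set $\mathcal L(m,m')\subset\F[[q]]$ with at most $\Lambda$ elements which contains $\overline{P_{p,m,m'}}$ for every $p$ satisfying the hypotheses of Proposition~\ref{RankOne}.
\end{proposition}

\begin{proof}
Write $P:=P_{p,m,m'}$, and assume that $P\not\equiv0$. For $\alpha,\beta\in\mathcal I$ and $i\in\{0,1\}$, put
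\[
\Pi_i(\alpha,\beta):=\langle g_i\circ\alpha,g_0\circ\beta\rangle\in\mathcal K,\qquad
\rho(\alpha,\beta):=\frac{\Pi_1(\alpha,\beta)}{\Pi_0(\alpha,\beta)},
\]
the latter whenever the denominator is nonzero. These functions depend only on the cosets $\Gamma'\alpha$ and $\Gamma'\beta$, and scalar matrices act trivially. By (\ref{Commute}), we have
\begin{equation}\label{Equivariance}
\Pi_i(\alpha,\beta)\circ\gamma=\Pi_i(\alpha\gamma,\beta\gamma)\qquad(\gamma\in\mathcal I).
\end{equation}
If $\alpha$ and $\beta$ are upper triangular, then
\[
\Pi_i(\alpha,\beta)=\frac{\langle G_i\circ\alpha,G_0\circ\beta\rangle}{(\theta\circ\alpha)^\kappa(\theta\circ\beta)^\kappa},
\]
where the denominator has constant term $1$. Therefore (\ref{Minor}) gives
\begin{equation}\label{Independent}
\rho(\alpha,\beta)\equiv\rho(\alpha,\beta')\qquad(\alpha\in A_m,\ \ \beta,\beta'\in A_{m'}),
\end{equation}
provided that $\Pi_0(\alpha,\beta)$ and $\Pi_0(\alpha,\beta')$ have nonzero reductions. As the pairing is symmetric, the same holds with $m$ and $m'$ interchanged.

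Let $\sigma_t:=\sm t001$, and define
\[
\varphi:=\rho(1,\sigma_{m'}\sigma_m^{-1})=\frac{\langle G_1(\tau),G_0(m'\tau/m)\rangle}{\langle G_0(\tau),G_0(m'\tau/m)\rangle}.
\]
The denominator on the right is $P(\tau/m)\not\equiv0$. We claim that $\overline\varphi\in\Phi$. Only the invariance under $\Gamma$ requires proof, and for this we use the two identities
\[
\varphi\circ\sigma_m=\rho(\sigma_m,\sigma_{m'}),\qquad\varphi\circ\sigma_{m'}^{-1}=\rho(\sigma_{m'}^{-1},\sigma_m^{-1}).
\]

Let $\gamma\in\Gamma'\cap\Gamma_0(m)$. Then $\sigma_m\gamma\in\Gamma'\sigma_m$, and by (\ref{Cosets}) we have $\sigma_{m'}\gamma\in\Gamma'\beta$ for some $\beta\in A_{m'}$. Equation (\ref{Equivariance}) gives
\[
\Pi_i(\sigma_m,\sigma_{m'})\circ\gamma=\Pi_i(\sigma_m,\beta).
\]
By Theorem~\ref{qexp}, the reduction of $\Pi_0(\sigma_m,\beta)$ is nonzero. Hence (\ref{Independent}) shows that $\varphi\circ\sigma_m\gamma\equiv\varphi\circ\sigma_m$. In other words, $\overline\varphi$ is fixed by
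\[
\sigma_m(\Gamma'\cap\Gamma_0(m))\sigma_m^{-1}=\Gamma'\cap\Gamma^0(m).
\]

Up to scalars, $\sigma_{m'}^{-1}$ and $\sigma_m^{-1}$ belong to $A_{m'}$ and $A_m$. We may therefore repeat the argument with the second identity and with $\gamma\in\Gamma'\cap\Gamma^0(m')$. This shows that $\overline\varphi$ is also fixed by $\Gamma'\cap\Gamma_0(m')$. Since $m$ and $m'$ are distinct primes not dividing $Np$, these two groups generate $\Gamma'$ by the Chinese Remainder Theorem. Finally, $\varphi$ lies in $\mathcal K$, and so it is fixed by some $\Gamma(L)$ with $N\mid L$ and $p\nmid L$. As $\Gamma'\,\Gamma(L)=\Gamma$, the claim follows.

Interchanging $m$ and $m'$, we obtain a second function $\varphi'$ with $\overline{\varphi'}\in\Phi$. Since $P(4\tau)=\langle G_1(m\tau),G_1(m'\tau)\rangle$, another application of (\ref{Minor}) gives
\[
P(\tau)P(4\tau)\equiv\langle G_1(m\tau),G_0(m'\tau)\rangle\,\langle G_0(m\tau),G_1(m'\tau)\rangle.
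\]
Dividing by $P(\tau)^2$, we arrive at
\begin{equation}\label{Functional}
\frac{P(4\tau)}{P(\tau)}\equiv\varphi(m\tau)\,\varphi'(m'\tau).
\end{equation}
By (\ref{PFormula}), we have $\overline P\in\F[[q]]$. The quotient $u$ of two nonzero solutions of (\ref{Functional}) in $\F[[q]]$ satisfies $u(q^4)=u(q)$, and so it is constant. We let $\mathcal L(m,m')$ consist of zero and all solutions of (\ref{Functional}), as $(\overline\varphi,\overline{\varphi'})$ ranges over $\Phi\times\Phi$.
\end{proof}

\subsection{The proof of Theorem~\ref{MainTheorem}}

We require an elementary lemma. For a vector or matrix $u$ over $\F$, let $\|u\|$ be the number of its nonzero entries.

\begin{lemma}\label{Tensor}
Let $u$ and $u'$ be vectors over $\F$ with $\|u-u'\|\geq R$ and $\|u+u'\|\geq R$, where $R>0$. Then the matrix $(u_au_b-u'_au'_b)_{a,b}$ has at least $R^2/4$ nonzero entries.
\end{lemma}

\begin{proof}
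Put $x:=u-u'$ and $y:=u+u'$. Twice the matrix is $(x_ay_b+y_ax_b)_{a,b}$. A row with $x_a\neq0$ is a nonzero multiple of $y+cx$ for some $c\in\F$. We are therefore done unless $\|y+cx\|<R/2$ for some $c$, which is necessarily nonzero. In that case more than $R/2$ indices $a$ satisfy $x_a\neq0$ and $y_a=-cx_a$. For any two such indices we have $x_ay_b+y_ax_b=-2cx_ax_b\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainTheorem}]
We first choose the residue classes. Put $J:=2\Lambda|\mathcal V|+1$. Each $n\geq1$ defines a function $\mathcal V\to\F$, which takes a series to its $n$th coefficient. There are finitely many such functions, and $F$ is not thin. Hence we can successively choose positive integers $n_1,\dots,n_J$ with the following properties:
\begin{enumerate}
\item All of the $n_j$ define the same function on $\mathcal V$, and $a(n_j)\not\equiv0$.
\item The square-free part of $n_j$ has a prime factor which does not divide $Nn_1\cdots n_{j-1}$.
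\end{enumerate}
By (2) and quadratic reciprocity, for each $i$ there is a reduced residue class $\mathcal P_i\subset1+N\Z$ whose primes $t$ satisfy
\begin{equation}\label{Signs}
\leg{n_i}t=-1,\qquad\leg{n_j}t=1\quad(j\neq i).
\end{equation}

Let $i\neq j$, and let $t\in\mathcal P_i$ be prime. Property (1) gives $b_t(n_i)\equiv b_t(n_j)$ and $a(n_i)\equiv a(n_j)$. By (\ref{Hecke}) and (\ref{Signs}), it follows that
\begin{equation}\label{SquareMultiples}
a(n_it^2)-a(n_jt^2)\equiv2a(n_i)\not\equiv0.
\end{equation}

For $p>2M$, let $u_p$ be the reduction of the vector $(c_p(n))_{1\leq n\leq M/2}$. Suppose that $p\in\mathcal P_i$ and $p'\in\mathcal P_j$ are primes greater than $2M$ with $F|T(p^2)\equiv F|T(p'^2)$. If $n\leq M/2$ is of the form $n_it^2$ or $n_jt^2$, then $\leg np=-\leg n{p'}$. In this case (\ref{cp}) gives
\[
c_p(n)-c_{p'}(n)\equiv\pm4a(n).
\]
By (\ref{SquareMultiples}), each prime $t\in\mathcal P_i$ with $t^2\max(n_i,n_j)\leq M/2$ supplies a position where $u_p$ and $u_{p'}$ differ, and these positions are distinct. Thus there is a constant $c>0$ such that, for all large $M$,
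\begin{equation}\label{Distance}
\|u_p-u_{p'}\|\geq2R,\qquad\text{where }R:=\frac{c\sqrt M}{\log M}.
\end{equation}

We now verify the hypothesis of Theorem~\ref{Criterion} with $\delta:=c^2/8$. Suppose that it fails for some large $M$ and some distinct $m,m'\in\mathcal M$. Then every class $\mathcal P_i$ contains a prime $p_i>2M$ with
\[
E_{p_i}(m,m')<R^2/8.
\]
For large $M$ this implies (\ref{Few}), and so Proposition~\ref{List} applies to each $p_i$. By the choice of $J$, three of these primes, say $p,p',p''$, give the same pair
\[
\left(\overline{P_{p,m,m'}},\ \overline{F|T(p^2)}\right)\in\mathcal L(m,m')\times\mathcal V.
\]
Inequality (\ref{Distance}) holds for any two of them. The vectors $u_p+u_{p'}$ and $u_p+u_{p''}$ differ in at least $2R$ positions, and so after relabeling we may assume that $\|u_p+u_{p'}\|\geq R$.

Consider the series
\[
Z:=h_p(m\tau)h_p(m'\tau)-h_{p'}(m\tau)h_{p'}(m'\tau).
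\]
If $1\leq a,b\leq M/2$, then $am+bm'<mm'$, and so this integer has no other representation as a combination of $m$ and $m'$ with nonnegative integer coefficients. The corresponding coefficient of $Z$ is $c_p(a)c_p(b)-c_{p'}(a)c_{p'}(b)$. By Lemma~\ref{Tensor}, the reduction $\overline Z$ has at least $R^2/4$ nonzero terms with exponent less than $mm'$.

On the other hand, we have $P_{p,m,m'}\equiv P_{p',m,m'}$. Hence $Z$ is congruent to twice the difference of the two sums in (\ref{PFormula}). A term of the sum for $p$ with exponent less than $mm'$ has $n<pm$ and $n'<pm'$. If it is nonzero modulo $\lambda$, then it is counted by $E_p(m,m')$. The same applies to $p'$. Therefore $\overline Z$ has at most
\[
E_p(m,m')+E_{p'}(m,m')<R^2/4
\]
nonzero terms in this range. This contradiction verifies the hypothesis of Theorem~\ref{Criterion}, and the theorem follows.
\end{proof}

\subsection{The proofs of Corollaries~\ref{Partitions} and~\ref{ClassNumbers}}

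\begin{proof}[Proof of Corollary~\ref{Partitions}]
By \cite[Sections~1 and~2]{ABR}, there is an integral cusp form $F$ of weight $(\ell^2-2)/2$ on $\Gamma_1(576)$ with
\[
F\equiv\sum_{\leg{-n}\ell=-1}p\left(\frac{n+1}{24}\right)q^n.
\]
In their notation, it is $f_{\ell,-1}(24\tau)$. Kiming and Olsson \cite{KimingOlsson} proved that a congruence $p(\ell n+b)\equiv0\pmod\ell$ can hold for all $n$ only if $24b\equiv1\pmod\ell$. Hence $F\not\equiv0$. Every exponent of $\overline F$ is prime to $6\ell$ and congruent to $23$ modulo $24$, and so it is not a square. Lemma~\ref{NotThin} shows that $F$ is not thin, and we apply Theorem~\ref{MainTheorem}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ClassNumbers}]
Let $S$ and $D_0$ be as in (3). For (1) and (2), we take $S=\emptyset$ and $D_0=-3$. Choose an odd prime $r$ with $\leg{D_0}r=-1$. Let $Q$ be a product of positive powers of the primes in $S\cup\{r\}$, so large that $n\equiv|D_0|\pmod Q$ forces $n/|D_0|$ to be a square in $\Q_v$ for each of these primes $v$.

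Zagier \cite{Zagier} showed that $\sum H(n)q^n$ is the holomorphic part of a real analytic modular form of weight $3/2$ on $\Gamma_0(4)$, whose non-holomorphic part is supported on the exponents $-j^2$. None of these exponents is congruent to $|D_0|$ modulo $r$. As in \cite{Beckwith}, sieving therefore removes the non-holomorphic part. We conclude that
\[
F:=12\sum_{n\equiv|D_0|\ (\mathrm{mod}\ Q)}H(n)q^n\in\Z[[q]]
\]
is a holomorphic modular form of weight $3/2$ on $\Gamma_1(N)$, where $N$ divides a power of $2Q$.

The coefficient of $q^{|D_0|}$ is $4h(D_0)$, $6h(D_0)$ or $12h(D_0)$, and so it is prime to $\ell$. By Lemma~\ref{NotThin}, $F$ is not thin. Theorem~\ref{MainTheorem} now gives (1).

If $-n=Df^2$, where $D$ is fundamental, then $12H(n)$ is an integer multiple of $h(D)$. Hence every $n$ counted by $\mathcal N_F(X)$ has the form $|D|f^2$, where $D$ belongs to the set $\mathfrak D'\subset\mathfrak D$ described in (3). For all large $X$, we obtain
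\[
\sum_{\substack{D\in\mathfrak D'\\|D|\leq X}}\frac1{\sqrt{|D|}}\geq\frac{\mathcal N_F(X)}{\sqrt X}\gg\frac{X^{1/5}}{(\log X)^3}.
\]
If the counting function of $\mathfrak D'$ were $o(X^{7/10}/(\log X)^3)$, then partial summation would contradict this bound. This proves (2) and (3).
\end{proof}

\subsection{Examples}

Let $F=\theta^3=1+6q+12q^2+8q^3+\cdots$, which has level $4$. Modulo $3$ we have $F\equiv\theta(3\tau)$, and so $F$ is thin. For $\ell\geq5$, the coefficient of $q^3$ and Lemma~\ref{NotThin} show that $F$ is not thin. The number of representations of $n$ as a sum of three squares is therefore prime to $\ell$ for $\gg X^{7/10}/(\log X)^3$ integers $n\leq X$.

The same form illustrates Lemmas~\ref{TraceG} and~\ref{Pairing}, which for $G_0$ only require that $p\equiv1\pmod4$. For $p=5$ we have $F|T(25)=6F$, and the first coefficients of $G_0$ are as follows.

\medskip
\begin{center}
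\begin{tabular}{|c|ccccccccccc|}
\hline
$n$&0&1&2&3&4&5&6&7&8&9&10\\
\hline
$a(5n)$&1&24&24&0&24&30&48&48&24&72&84\\
\hline
\end{tabular}
\end{center}
\medskip

\noindent We find that
\[
h_5=-24+144q^2+\cdots,\qquad(G_0^*G_0^*)^\circ=1152q+6912q^2+\cdots.
\]
Equation (\ref{PairingFormula}) then gives
\[
\langle G_0,G_0\rangle=576\,(1+12q+60q^2+\cdots)=576\,\theta^6,
\]
which has level $4$, as it should.

\end{document}
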